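\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}
\title{Density of Axiom A among $C^1$-diffeomorphisms of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $C^1$-diffeomorphism of a closed surface is a $C^1$-limit of diffeomorphisms which satisfy Axiom A and the no-cycle condition. This is Smale's density conjecture. In particular, $\Omega$-stable dynamics are open and dense on surfaces, and the Newhouse phenomenon does not occur in the $C^1$-topology.
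\end{abstract}

\section*{Introduction}

The stability theory initiated by Smale \cite{Sm67} asks two questions: which dynamics are stable, and are the stable ones dense?

For $C^1$-diffeomorphisms the first question is settled. Structural stability is equivalent to Axiom A with strong transversality \cite{Ri,Rs,Ma88}, and $\Omega$-stability is equivalent to Axiom A without cycles \cite{Sm70,Pa}. Berger and Kocsard \cite{BK} extended the sufficiency of the first condition to the inverse limits of endomorphisms. They used this to exhibit hyperbolic dynamics inside the unfolding of a homoclinic tangency.

The second question has a positive answer in dimension one \cite{Ja,KSS}. It has a negative answer in dimension at least three \cite{AS,Si}, and also on surfaces for the $C^2$-topology, because of the robust tangencies of Newhouse \cite{Ne70,Ne74}. The remaining case, that of surfaces in the $C^1$-topology, is known as Smale's conjecture. We prove it here.

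\begin{theorem}[Main result]\label{main}
Let $M$ be a closed surface. The diffeomorphisms which satisfy Axiom A and the no-cycle condition form an open and dense subset of $\Diff^1(M)$.
\end{theorem}

Let us recall the closest earlier results. A $C^1$-generic surface diffeomorphism which is not hyperbolic has infinitely many sinks or sources \cite{Ma82}. By Pujals and Sambarino \cite{PS}, it is a limit of diffeomorphisms with a homoclinic tangency. The possible obstructions to the conjecture were described in \cite{ABCD}, and the set where domination fails was studied in \cite{PR,CP}. After a work of Ures \cite{Ur}, Moreira \cite{Mo} proved that regular Cantor sets have no $C^1$-stable intersection, so that the tangencies of a horseshoe are not $C^1$-robust. His method gave the density of hyperbolicity for a class of skew-product models of H\'enon maps \cite{MMP}.

To use Moreira's idea for an arbitrary diffeomorphism one needs uniform hyperbolicity, which is exactly what is missing. We obtain it by leaving the class of diffeomorphisms for a while. The proof has three steps.
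\begin{enumerate}
\item A piecewise affine perturbation with small Lipschitz constant makes the dynamics \emph{uniformly} hyperbolic, at the price of corners along a finite graph $S$ (\S\ref{s:A}).
\item We create finitely many sinks and sources, so that every unstable curve meets the basin of an attractor and every stable curve meets the basin of a repeller (\S\ref{s:B}).
\item We slide the points of $S$ along $S$ until each of them lies in one of these basins (\S\ref{s:C}). The corners are then not recurrent, and can be smoothed.
\end{enumerate}
The first step uses Theorem B of \cite{PS}, conjugacies supported on towers as in \cite{BCW}, Thurston's jiggling \cite{Th}, and the avalanche principle of \cite{GS}. The second uses the growth lemma for hyperbolic maps with singularities \cite{Pe,Ch} and a ``derived from Anosov'' surgery \cite{Sm67}. In the third, the idea of widening gaps by a perturbation spread along many iterates is that of \cite{Ur,Mo}, and the control of recurrences is in the spirit of \cite{Ts}.

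\section{Notations and definitions}

The surface $M$ is closed, connected and Riemannian, with distance $d$. \emph{Smooth} means $C^\infty$. The letters $c,C$ denote positive constants which may change from line to line. Nearby tangent vectors are compared in charts.

\subsection{Sequences of linear maps}

Let $(A_t)$ be a sequence of isomorphisms between Euclidean planes, with $\|A_t^{\pm1}\|$ bounded. For $s\le t$ put $A_{s,t}=A_{t-1}\cdots A_s$ and
\[\Delta(s,t)=\Delta(t,s)=\log\big(\|A_{s,t}\|\,\|A_{s,t}^{-1}\|\big).\]
This is the distance between two points of the hyperbolic plane, namely the conformal structures at times $s$ and $t$ pulled back to a common time. We have
\begin{equation}\label{norm}
2\log\|A_{s,t}^{\pm1}\|=\Delta(s,t)\pm\log|\det A_{s,t}|.
\end{equation}
The \emph{diameter} of the sequence is $\sup\Delta$. Three times $a<b<c$ form a \emph{turn of size} $\Delta(a,b)+\Delta(b,c)-\Delta(a,c)$. These words apply to an orbit through its sequence of derivatives.

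The sequence is \emph{hyperbolic} if there are invariant lines $E_t,F_t$, with angle bounded from below, such that $\|A_{s,t}|E_s\|$ and $\|A_{s,t}^{-1}|F_t\|$ are at most $C\lambda^{s-t}$ for some $\lambda>1$. A periodic hyperbolic sequence is \emph{$\eps$-dominated} if for every $t$
\[\angle(E_t,F_t)\ge\eps\qquad\text{and}\qquad \sum_{s\le t}\frac{\|A_{s,t}|E_s\|}{\|A_{s,t}|F_s\|}\le\eps^{-3}.\]
We use two classical facts.
\begin{itemize}
\item[(F1)] Suppose that all sufficiently long windows of a sequence are sufficiently close to windows of hyperbolic sequences with given constants. Then the sequence is hyperbolic with uniform constants, and the splittings are close at the middle of the windows \cite{Pal}.
\item[(F2)] A continuous cocycle over a compact space with $\Delta(0,n)\ge cn-C$ has a dominated splitting \cite{BG}. It is then hyperbolic if every ergodic measure has one positive and one negative exponent.
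\end{itemize}
We also use two theorems on a smooth diffeomorphism $f$ of $M$.

\begin{theorem}[{\cite[Thm.~B]{PS}}]\label{PS}
A compact invariant set with a dominated splitting, all of whose periodic points are hyperbolic saddles, is the union of a hyperbolic set and of finitely many normally hyperbolic periodic curves on which the return map is conjugate to an irrational rotation.
\end{theorem}

Such a curve is isolated, persistent and smooth, and a perturbation along it makes its rotation number rational. So a $C^\infty$-generic diffeomorphism has none. We call \emph{typical} a smooth diffeomorphism with no such curve and with only hyperbolic periodic points.

\begin{theorem}[{\cite[Thm.~3.1]{BC}}]\label{tower}
For every $n$ there is $n'$ with the following property. If a compact invariant set has no periodic point of period at most $n'$, then each of its orbits meets an open set $V$ such that $\bar V,f(\bar V),\dots,f^n(\bar V)$ are pairwise disjoint. The components of $V$ can be taken arbitrarily small.
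\end{theorem}

\subsection{Broken diffeomorphisms}

Let $S\subset M$ be a finite graph formed by the edges of straight triangles in finitely many disjoint charts. Its \emph{faces} are the closures of the components of $M\setminus S$. A \emph{broken diffeomorphism} is a homeomorphism $g$ whose restriction to each face extends to a smooth local diffeomorphism, called a \emph{branch}. Closeness of broken diffeomorphisms means $C^1$-closeness of the branches on their faces. A \emph{perturbation} of $g$ is a map $\psi\circ g$ with $\psi$ smooth and $C^1$-close to the identity; it has the same graph $S$.

A \emph{chain} is an orbit $(x_t)$ together with a choice, for each $t$, of a face containing $x_t$. It defines a sequence of derivatives. We say that $g$ is \emph{hyperbolic} if there are open sets $\cA,\cB$, the \emph{traps}, such that:
\begin{enumerate}[(i)]
\item $g(\bar\cA)\subset\cA$ and $g^{-1}(\bar\cB)\subset\cB$, and the maximal invariant sets of $\cA$ and $\cB$ are hyperbolic and disjoint from $S$;
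\item the chains in the maximal invariant set $K$ of $M\setminus(\cA\cup\cB)$ are hyperbolic, with uniform constants;
\item whenever such a chain has $x_t$ on an edge, this edge is transverse to $E_t$ and to $F_t$.
\end{enumerate}
By (F1) and compactness, this property persists under perturbation. Put
\[W_j=M\setminus\big(g^j(\cA)\cup g^{-j}(\cB)\big).\]
Then $W_j\subset\operatorname{int}W_{j+1}$, and an orbit which leaves $W_j$ never comes back. Replacing the traps by $g^{-k}(\cA)$ and $g^k(\cB)$, we may suppose that $W_5$ is as close to $K$ as we wish.

A \emph{triple $r$-contact} is an orbit segment in $W_5$ which comes within distance $r$ of $S$ at three different times, or within distance $r$ of a vertex at one time and of $S$ at another. We say that $g$ is in \emph{general position} if $S$ contains no periodic point, there is no triple $0$-contact, and $g^k(S)$ is transverse to $S$ for all $k\ge1$. By the multijet transversality theorem, applied to each finite sequence of branches, a generic perturbation is in general position.

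\subsection{Unstable curves}

Fix a small $\vartheta>0$. Then take $W_5$ close enough to $K$, and then a small $\ell>0$. A \emph{$u$-curve} is an arc in $W_5$ of length at most $\ell$, all of whose chords make an angle at most $\vartheta$ with one line $F_t$ of a chain in $K$, based within distance $\vartheta$ of the arc. The $u$-curves of length bounded from below form a compact family. We define \emph{$s$-curves} in the same way for $g^{-1}$.

The past of a chain can be glued to the future of any chain through the same point. So the usual cone argument gives $\lambda>1$ and $n_0$ such that the following holds for $g$ and its perturbations. Suppose that the first $n$ iterates of a $u$-curve are short, stay in $W_5$ and do not cross $S$. Then:
\begin{itemize}
\item they are Lipschitz graphs, uniformly transverse to the edges they approach;
\item their tangent vectors are stretched by at least $c\max(\lambda^n,\|Dg^n\|)$;
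\item the $n$-th iterate is a $u$-curve if $n\ge n_0$.
\end{itemize}
The distortion along such an arc is bounded for $g$. For a perturbation it is at most $Ce^{\eta n}$, where $\eta$ tends to $0$ with the size of the perturbation. By (iii), the same statements hold for short arcs of edges.

\begin{lemma}\label{growth}
Suppose that $g$ has no triple $0$-contact of length at most $m$. There is $\ell_m>0$ such that, for $g$ and its small perturbations, every $u$-curve $\gamma$ of length $|\gamma|\le\ell_m$ contains an arc of length at least $c|\gamma|$ with the following property. As long as they remain in $W_5$, its iterates up to time $m$ are at a distance from $S$ larger than their length. The constant $c$ does not depend on $m$.
\end{lemma}
\begin{proof}
If $\ell_m$ is small, at most two of these iterates of $\gamma$ come within their own length of $S$. At such a time, by transversality, the points within distance $r$ of $S$ fill a bounded number of subarcs of length $O(r)$. So we can keep a subarc of definite proportion which is as required.
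\end{proof}

For $m$ large, the $m$-th iterate of this arc is at least twice as long as $\gamma$. Hence:
\begin{itemize}
\item[(G)] every $u$-curve has an iterate which meets $\cA$ or contains a $u$-curve of length $\ell_m$.
\end{itemize}
We say that $g$ \emph{leaks} if every $u$-curve has a forward iterate which meets $\cA$, and every $s$-curve has a backward iterate which meets $\cB$. By (G) and compactness, this persists under perturbation, provided that there is no triple $0$-contact of length at most $m$.

\section{Applications of Main Theorem \ref{main}}

\subsection{Stability and finiteness of attractors}
The spectral decomposition and the $\Omega$-stability theorem \cite{Sm67,Sm70} give the following.

\begin{corollary}
There is an open and dense subset of $\Diff^1(M)$ formed by $\Omega$-stable diffeomorphisms. Each of them has finitely many attractors, whose basins have a dense union, and the topological entropy is locally constant on this set. In particular, a $C^1$-generic surface diffeomorphism has finitely many sinks and sources.
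\end{corollary}

\subsection{Homoclinic tangencies and H\'enon maps}
A diffeomorphism which satisfies Axiom A without cycles has no homoclinic tangency. Moreover, an embedding of the closed disk into its interior extends to a diffeomorphism of the sphere.

\begin{corollary}
The diffeomorphisms with a homoclinic tangency are nowhere dense in $\Diff^1(M)$. Every $C^1$-embedding of the closed disk into its interior, for instance a H\'enon map on a trapping disk, is a $C^1$-limit of embeddings whose chain recurrent set is hyperbolic.
\end{corollary}

\begin{remark}
Strong transversality cannot be added to Theorem \ref{main}, since structurally stable diffeomorphisms are not $C^1$-dense on the $2$-torus \cite{Wi}.
\end{remark}

\section{Proof of Main Theorem \ref{main}}

Openness is classical \cite{Sm70}. Let $f_0\in\Diff^1(M)$ and let $\eps>0$ be small. In expressions of the form $C\eps$, the constant depends only on $M$ and $f_0$.

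\begin{proposition}\label{A}
There are a hyperbolic broken diffeomorphism $g$ in general position, $C\eps$-close to $f_0$, and an open neighborhood $U$ of $S$, such that no periodic orbit in $K\setminus S$ which meets $U$ is $\eps$-dominated.
\end{proposition}

\begin{proposition}\label{B}
Such a map $g$ is $C\eps$-close to a hyperbolic broken diffeomorphism which leaks and is in general position.
\end{proposition}

\begin{proposition}\label{C}
A hyperbolic broken diffeomorphism which leaks and is in general position has arbitrarily small perturbations for which $K\cap S=\varnothing$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
The three propositions give a broken diffeomorphism $g$, $C\eps$-close to $f_0$, whose chain recurrent set $\mathcal R$ is hyperbolic and disjoint from $S$. Fix a neighborhood of $S$ with closure disjoint from $\mathcal R$, and mollify $g$ in it.

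Up to an arbitrarily small error, the derivative of the resulting smooth map $\tilde g$ is an average of nearby derivatives of $g$. So $\tilde g$ is $C\eps$-close to $f_0$ in the $C^1$-topology, and it is a diffeomorphism. It is also arbitrarily $C^0$-close to $g$. Hence its chain recurrent set lies in a small neighborhood of $\mathcal R$, where $\tilde g=g$, and is therefore hyperbolic. This is equivalent to Axiom A and the no-cycle condition.
\end{proof}

\section{Proof of Proposition \ref{A}}\label{s:A}

The idea is the following. Hyperbolicity fails because the path of conformal structures along an orbit turns back. A zigzag placed at the tip of a turn prevents this cancellation, and so it produces expansion.

\subsection{Constants}
Domination is an open condition, and a dominated sequence has turns of bounded size. So there are $L_0$ and a small $\eps_1\in(0,\eps)$ such that
\begin{equation}\label{L0}
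\text{a sequence $\eps_1$-close to an $\eps$-dominated one has no turn of size $\ge L_0$.}
\end{equation}
Put $\theta=c\,\eps_1$, where $c$ is the constant given in \S\ref{s:jig}; it depends only on $f_0$. Fix $L\ge L_0$, large with respect to $\theta$ and larger than $\Delta(t,t+1)$ for all the maps considered. Put $D=5\cdot10^4L$.

In this section $\cP$ is a finite set of sinks and sources of a smooth diffeomorphism $f$, and $K$ is the complement of their basins (backward basins for the sources). We enlarge $\cP$ several times. This only shrinks $K$.

\subsection{Removing the almost conformal orbits}

\begin{lemma}\label{conf}
There are a typical $f$, $C\eps$-close to $f_0$, and a set $\cP$ such that every orbit in $K$ has diameter larger than $D$.
\end{lemma}
\begin{proof}
Start from a typical $f$ close to $f_0$. Let $X_0$ be the compact set of orbits in $K$ with diameter at most $D+4$. Choose a finite sequence $(a_t,b_t)_{0\le t\le n_1}$ in $\mathbb R^2$ which goes from $0$ to $(e^{2D},0)$, then to $(0,e^{2D})$, and back to $0$, by steps of size at most $\eps e^{-2D}$. Let $k$ be the number of sets of diameter $1$ needed to cover a hyperbolic ball of radius $D+4$.

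The periodic orbits in $X_0$ are sinks or sources. We put those of small period in $\cP$. Theorem \ref{tower} then gives a tower over $X_0$ of height $(k+2)n_1$, whose base $V$ has finitely many small components, each meeting $X_0$.

Cut the column over a component into consecutive windows of length $n_1$. By the pigeonhole principle, one window $[t_0,t_0+n_1]$ has the following property: for each of its times $t$ there is a time $0\le t'<t_0$ with $\Delta(t,t')\le2$ on the whole component.

Let $\chi$ be a cutoff function supported in $V$ and equal to $1$ near a compact subset of $V$ which meets every orbit of $X_0$. In a chart of the component, for small $h>0$, put
\[\phi_t(x,y)=\big(x,\ y+h\,\chi(x,y)\,(a_t\sin(x/h)+b_t\cos(x/h))\big).\]
Let $\Phi$ be equal to $f^{t_0+t}\phi_tf^{-t_0-t}$ on the level $t_0+t$ of the column, and to the identity elsewhere. The derivative of $\phi_{t+1}\phi_t^{-1}$ is $I+O(\eps e^{-2D})+O(h)$, and $\Delta\le D+5$ in the column. Hence $\tilde f=\Phi f\Phi^{-1}$ is $C\eps$-close to $f$, and it is typical.

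An orbit of $X_0$ passes where $\chi=1$. At some level, $D\phi_t$ is then close to a shear of coefficient at least $e^{2D}/2$. So the corresponding $\tilde f$-orbit has diameter larger than $D$. Any other orbit of $K$ has diameter larger than $D+4$. By the choice of the windows, it has diameter larger than $D$ on the times at which $\Phi$ is locally the identity.
\end{proof}

\subsection{Free segments}\label{s:free}
Fix $T\in[10^4L,10^4L+1]$ which is not the size of a turn of a periodic orbit. Let $K_0\subset K$ be the set of orbits with no turn larger than $T$.

By compactness, every long enough window of an orbit in $K$ has diameter larger than $D\ge4T$. On $K_0$, such a window $[0,n]$ satisfies $\Delta(0,n)\ge2T$, and hence $\Delta(0,kn)\ge kT$. So $K_0$ is dominated by (F2). By Theorem \ref{PS}, the complement in $K_0$ of the basins of all sinks and sources is a hyperbolic set of saddle type. Sinks and sources cannot accumulate on it. Hence $K_0$ contains finitely many of them. We add them to $\cP$, and $K_0$ becomes hyperbolic.

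For $x\in K$, let $\tau(x)$ be the largest size of a turn of its orbit in the window $[0,N]$. We fix $N$ so large that the orbits on which $\tau\le T$ form a hyperbolic set. A point of an orbit segment is \emph{inner} if it is more than $3N$ steps away from both ends. There is $N_1$ such that every segment in $K$ of length at least $N_1$, with $\tau\le T$ at its inner points, has $\Delta>L$ between its ends.

Add to $\cP$ the sinks and sources of period at most $N_2=N_1+2N$. Let $O$ be a very small open neighborhood of the finitely many saddles of period at most $N_2$. Put
\[X=\{x\in K\setminus O:\tau(x)\ge T\},\qquad X^\circ=\{x\in K\setminus\bar O:\tau(x)>T\}.\]
A segment in $K$ is \emph{free} if none of its inner points is in $X^\circ$. An \emph{obstruction} is a free segment of positive length with $\Delta\le L$ between its ends.

\begin{lemma}\label{free}
Free segments are hyperbolic with uniform constants. In particular, obstructions have bounded length and form a compact set. No obstruction goes from time $t$ to time $p+t'$ along the orbit of a point $x\in X$ with $f^p(x)=x$, $p\ge1$ and $0\le t,t'\le N$.
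\end{lemma}
\begin{proof}
Suppose that a free segment has an inner point with $\tau>T$. This point lies in $\bar O$, near a saddle $q$ with $\tau(q)>T$. One period later or earlier the orbit is again near $q$ and has $\tau>T$, so it is again in $\bar O$ if the point is inner. Thus the whole segment stays near the orbit of $q$. Every other free segment has $\tau\le T$ at its inner points. The first claim follows in both cases.

In the last claim we have $p>N_2$, so the segment is longer than $N_1$. If it is an obstruction, it must stay near a saddle $q$ as above, and so does the whole orbit of $x$. Then $x$ is on the orbit of $q$, which contradicts $x\notin O$.
\end{proof}

So there are $c_*,C_*>0$ such that a free segment of length $n$ has
\begin{equation}\label{cstar}
\log\|(Df^n)^{\pm1}\|\ge c_*n-C_*.
\end{equation}
Moreover, cutting it at $k$ times increases the sum of the logarithms of these norms by at most $kC_*$. Put $j_0=c_*/(2C_*+2L)$. Choose $n_*$ and $\eta>0$ with
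\begin{equation}\label{choice}
(C_*+T)/n_*+T\eta<j_0 .
\end{equation}

Suppose that an ergodic measure $\mu$ has $\int\log\|Df^{n_*}\|\,d\mu<-\eta n_*$. By Pliss' lemma, some recurrent point of its support is the center of a ball of uniform radius which is exponentially contracted. So $\mu$ is carried by a sink whose basin contains such a ball, and there are finitely many such sinks. We add them to $\cP$, together with the analogous sources, and we replace $X$ by its intersection with the new set $K$. From now on, every ergodic measure on $K$ satisfies
\begin{equation}\label{an}
\frac1{n_*}\int\log\|Df^{\pm n_*}\|\,d\mu\ge-\eta .
\end{equation}

\subsection{Junctions}

\begin{lemma}\label{J}
There is an open set $J$, the interior of a finite union of small disjoint compact domains avoiding $\cP$, such that:
\begin{enumerate}[(J1)]
\item every orbit meets $\partial J$ at most twice, and periodic orbits do not meet it;
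\item every $x\in X$ visits $J$ at a time in $[-N,2N]$;
\item no obstruction has both ends in $\bar J$ and no intermediate point in $J$;
\item there is a compact set $Q\subset K$ such that visits to $Q$ are more than $N$ steps apart, every $x\in Q$ has three visits to $J$ in $[0,N]$ forming a turn larger than $T/2$, and $\mu(\bar J)\le15(\mu(Q)+\eta)$ for every invariant probability $\mu$ on $K$;
\item every point of $\bar J$ has a turn larger than $T/2$ in $[-N,N]$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Candidates.} Let $x\in X$ have a turn $a<b<c$ of size at least $T$ in $[0,N]$. Then $\Delta(a,b)$ and $\Delta(b,c)$ are at least $T/2$. Going forward from $a$, take the first times at which the distance to $a$ exceeds $8kL$, for $0\le k\le14$. Do the same forward from $b$ and backward from $c$. The fifteen times of each list are at mutual distance at least $7L$.

We can thus select five times in each list, so that the fifteen selected \emph{candidates} are at mutual distance larger than $3L$. One candidate from each of the three groups gives a turn of size at least $T-6\cdot113L>T/2$. These properties hold on a neighborhood of $x$.

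Cover $X$ by small closed disks $Q_1,\dots,Q_k$, each with its own candidates. By Lemma \ref{free} and compactness, we can suppose that a neighborhood of $Q_i$ is disjoint from its first $N_2$ iterates, and that no obstruction joins candidate times of two different visits to this neighborhood.

All boundary curves below are chosen generic. Since $f$ has countably many periodic points, transversality ensures that no periodic orbit meets these curves and that every orbit meets their union at most twice. So they are null for every invariant measure, and their thin neighborhoods have uniformly small measure.

\emph{Induction.} We start from $J=\varnothing$ and treat the disks in turn, preserving (J1) and (J3). Let $Q_i'$ be the compact set of points of $Q_i\cap K$ which do not visit the current set $J$ during $[-N,2N]$.

For a candidate $t$, let $G_t$ be the set of $x\in K$ such that $f^t(x)\notin\bar J$, and $f^t(x)$ is not joined to a point of $\bar J$, in either order, by an obstruction with no intermediate point in $J$. This set is open in $K$.

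For $x\in Q_i'$, at most four visits to $\bar J$ can prevent $x$ from belonging to $G_t$. They are the last visit to $J$ before the window, the first one after it, and two visits to $\partial J$. Each of them is within distance $L$ of at most one candidate. Hence the five sets $G_t$ of each group cover $Q_i'$.

Choose compact domains $D_t$, very close to $Q_i'$, with $D_t\cap K\subset G_t$, such that the interiors of the five domains of each group still cover $Q_i'$. We can suppose that $f^t(D_t)$ is disjoint from $\bar J$ and from $\cP$. Add the interiors of the fifteen sets $f^t(D_t)$ to $J$.

Property (J3) is preserved. For a new end and an old end, this follows from the definition of $G_t$. For two new ends, it follows from the choice of the candidates and of $Q_i$.

\emph{Conclusion.} Properties (J2) and (J5) hold by construction. Put $Q=\bigcup_iQ_i'$. A point of $Q_i'$ visits $J$ during $[0,N]$ after stage $i$. So none of its iterates of order in $[-N,N]$ lies in $Q_j'$ for $j>i$. Finally, $(D_t\cap K)\setminus Q_i'$ lies in an arbitrarily thin neighborhood of finitely many iterates of the earlier boundary curves and of $\partial Q_i$. So we can make its measure at most $\eta/k$ for every invariant probability. This gives (J4).
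\end{proof}

By (J2), a segment in $K$ with no intermediate point in $J$ is free. By (J3), it has $\Delta>L$ if both its ends are in $\bar J$.

\subsection{Jiggling}\label{s:jig}
Fix $N_3$ so large that every free segment of length at least $N_3$ has $\Delta>L$, and that its most contracted direction is determined by its first $N_3$ steps up to an angle $e^{-L}$. We require the same in negative time.

For $x\in K\cap\bar J$, consider the integers $1\le n\le N_3$ such that $x$ does not visit $J$ during $(0,n)$, and such that $f^n(x)\in\bar J$ or $n=N_3$. Let $\mathcal S(x)$ be the set of the most contracted directions of the corresponding maps $Df^n(x)$. Define $\mathcal U(x)$ in the same way with $f^{-1}$. By (J1), these sets have at most three elements. They are upper semicontinuous in $x$.

In an almost isometric chart around each piece of $J$, take the equilateral triangulation of small mesh $h$. To each triangle we attach at most three directions $u$ and three directions $s$. They approximate, within $\theta/10$, all elements of $\mathcal U(x)$ and $\mathcal S(x)$ for $x$ within a distance $r$ of the triangle. By semicontinuity this is possible with $r>0$ independent of $h$.

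First we move the vertices one at a time, by at most $h/10$. Each vertex has a bounded number of conditions to avoid. So we can arrange that every edge makes an angle at least $c_0$ with the directions attached to the adjacent triangles, where $c_0>0$ is universal.

Next we define a homeomorphism $\psi_h$, affine on each triangle, by displacing each vertex lying in $J$ by at most $c'\eps_1h$. The other vertices stay fixed. The constant $c'$ is chosen so that the branches of
\[g_h=f\circ\psi_h\]
are $\eps_1/2$-close to $f$. A triangle is \emph{active} if it has a vertex in $J$, and $S$ is the union of the edges of the active triangles.

We choose the displacements one at a time. When the last displaced vertex of a triangle is treated, $\det(D\psi_h\,u,s)$ is an affine function of its displacement. The gradient of this function has norm at least $c/h$, because the opposite edge is transverse to $u$. There are boundedly many such functions at each vertex. So, with $\theta=c\,\eps_1$ and $c$ small, we can ensure that
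\[\angle(D\psi_h\,u,s)\ge2\theta\]
on every active triangle, for all attached directions $u$ and $s$.

\subsection{Hyperbolicity}
Fix small traps around the sinks and the sources of $\cP$. Let $\Sigma$ be the compact set of limits, as $h\to0$, of the chains of $g_h$ which stay outside the traps. An element of $\Sigma$ consists of:
\begin{itemize}
\item an $f$-orbit $(x_t)$ in $K$;
\item a set of \emph{marked} times, at which the face was an active triangle; it contains the visits to $J$ and is contained in the visits to $\bar J$;
\item matrices $P_t$ close to $I$, equal to $I$ at unmarked times, with $\angle(P_tu,s)\ge\theta$ at marked times for all $u\in\mathcal U(x_t)$ and $s\in\mathcal S(x_t)$.
\end{itemize}
We show that the cocycle $Df(x_t)P_t$ is hyperbolic over $\Sigma$.

A \emph{block} is a segment between consecutive marked times. It is free and has $\Delta>L$. Let $A$ be the derivative of $f$ along a block. A vector making an angle at least $\theta/2$ with the most contracted direction of $A$ is stretched by at least $\theta\|A\|/4$. Its image makes an angle $O(e^{-L}/\theta)$ with the corresponding direction of $\mathcal U$. As $L$ is large, the next matrix $P_t$ puts it in the same position for the next block. Therefore the product $\Pi$ of the cocycle over consecutive blocks $A_1,\dots,A_k$ satisfies
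\begin{equation}\label{aval}
\log\|\Pi^{\pm1}\|\ge\sum_i\big(\log\|A_i^{\pm1}\|-L/4\big).
\end{equation}
The estimate for the inverse follows from $\|\Pi^{-1}\|=\|\Pi\|/|\det\Pi|$. The same argument applies if the first or the last block is incomplete and longer than $N_3$.

Adding the two inequalities, we see that $\Delta$ for $\Pi$ is at least half the sum of the values of $\Delta$ on the blocks. By Lemma \ref{free}, it grows linearly with time. So the cocycle has a dominated splitting $E\oplus F$ by (F2). The argument also shows that at every visit to $\bar J$, marked or not, $F_t$ is $\theta$-close to $\mathcal U(x_t)$ and $P_tE_t$ is $\theta$-close to $\mathcal S(x_t)$.

Consider an ergodic measure on $\Sigma$, with projection $\mu$ and largest exponent $\chi$. Let $j=\mu(\bar J)$ be the frequency of the marked times. By \eqref{aval} and \eqref{cstar},
\[\chi\ge c_*-(C_*+L)j,\]
which is positive if $j\le j_0$.

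If $j>j_0$, we also cut the orbit every $n_*$ steps, which costs at most $C_*$ per cut. The function $\log\|Df^{t-s}(x_s)\|$ is subadditive. By \eqref{norm}, each turn given by (J4) improves subadditivity by $T/4$. These turns occupy disjoint windows, and each cut destroys at most one of them. Averaging over the position of the cuts and using \eqref{an}, we get
\[\chi\ge-\eta-\frac{C_*+T/4}{n_*}+\frac T4\,\mu(Q)-Lj .\]
Since $\mu(Q)\ge j/15-\eta$ and $T\ge10^4L$, this is positive by \eqref{choice}. The same estimates for the inverse show that the other exponent is negative. So the cocycle is hyperbolic by (F2).

By (F1), the chains of $g_h$ outside the traps are uniformly hyperbolic for small $h$, with splittings close to those over $\Sigma$. Since $\eps_1$ is small with respect to $c_0$, the edges are transverse to $E$ and $F$. Thus $g_h$ is a hyperbolic broken diffeomorphism. Let $g$ be a small perturbation of $g_h$ in general position.

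Let $U$ be a small neighborhood of $\bar J$. Along a periodic orbit of $g$ which meets $U$, the sequence $Dg$ is $\eps_1$-close to the sequence $Df$. By (J5), the latter has a turn larger than $T/3>L_0$. By \eqref{L0}, the orbit is not $\eps$-dominated. \qed

\section{Proof of Proposition \ref{B}}\label{s:B}

Fix $0<\eta<\min(\eps,\frac12\log\lambda)$.

\subsection{Where the unstable curves go}

\begin{lemma}\label{where}
Every $u$-curve $\gamma$ satisfies one of the following.
\begin{enumerate}[(a)]
\item An iterate of $\gamma$ meets $\cA$, or meets the basin of a hyperbolic attracting set disjoint from $U$.
\item There are saddles $q\in K$ of arbitrarily large period $p$, whose orbits avoid $S$ and meet $U$, such that $|\det Dg^p(q)|\le e^{\eta p}$ and an iterate of $\gamma$ crosses $W^s_{loc}(q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that no iterate of $\gamma$ meets $\cA$. Let $\nu$ be the normalized length on $\gamma$.

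\emph{Growth.} Fix $m$ large. Cut the iterates of $\gamma$ along $S$. Every $m$ steps, also subdivide the long pieces into arcs of length between $\ell_m/2$ and $\ell_m$. Let $Z_n$ be the sum, over the pieces of $g^n(\gamma)$, of the supremum of the density of $g^n_*\nu$.

In $m$ steps, $S$ cuts a piece into a number of parts which is bounded independently of $m$, and the density is divided by at least $c\lambda^m$. By bounded distortion, the subdivided pieces contribute a bounded amount. Hence $Z_{n+m}\le Z_n/2+C$, and $(Z_n)$ is bounded.

Let $r_n(x)$ be the distance from $g^n(x)$ to the union of $S$ and of the ends of its piece. By transversality,
\begin{equation}\label{rn}
\nu\{r_n<r\}\le Cr\qquad\text{for all }n,r.
\end{equation}
Call $n$ a \emph{$\rho$-good} time for $x$ if $r_k(x)\ge\rho(1+|k-n|)^{-2}$ for all $k\ge0$. By \eqref{rn}, this fails with probability at most $C\rho$. By Fatou's lemma, almost every $x$ has infinitely many $\rho$-good times for some $\rho>0$.

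\emph{Jacobian.} We have $\int|\det Dg^n|=\operatorname{area}(M)$. By the Borel--Cantelli lemma,
\begin{equation}\label{det}
\limsup_n\tfrac1n\log|\det Dg^n(x)|\le0
\end{equation}
for Lebesgue almost every $x\in M$. An orbit with a good time approaches $S$ at most polynomially fast. So it has a local stable manifold, along which the left-hand side of \eqref{det} is constant. These manifolds form an absolutely continuous lamination \cite{KS}. Hence \eqref{det} also holds $\nu$-almost everywhere.

\emph{First case: almost every $x$ visits each compact subset of $U$ finitely many times.} Let $\mu$ be a limit of Ces\`aro averages of $g^n_*\nu$. Then $\mu(U)=0$, so its support is a hyperbolic set disjoint from $U$.

By \eqref{rn}, half of the mass of $g^n_*\nu$ lies on pieces of length bounded from below, with bounded distortion. So the support of $\mu$ contains a limit of such pieces, which is an unstable arc. It therefore contains a nonempty compact invariant union of unstable manifolds. This is an attracting set, and the iterates of $\gamma$ accumulate on it. So (a) holds.

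\emph{Second case.} Otherwise, there is $x\in\gamma$ which visits a compact subset of $U$ infinitely often, has infinitely many $\rho$-good times and satisfies \eqref{det}. We can also suppose that $x$ is not on the stable set of a periodic point, since this excludes only countably many points of $\gamma$.

Choose good times $n_1<n_2$, with $n_2$ arbitrarily large with respect to $n_1$, such that $\zeta=d(g^{n_1}x,g^{n_2}x)$ is very small with respect to $\rho$. By shadowing, the corresponding periodic sequence of branches has a periodic orbit. At time $t$ it is within distance $C\zeta\lambda^{-\min(t-n_1,n_2-t)}$ of $g^t(x)$, which is much less than $r_t(x)$. So it is an orbit of $g$, and it avoids $S$.

This orbit meets $U$ and satisfies the bound on the Jacobian. Its minimal period tends to infinity with $n_2$, because $x$ is not on a periodic stable set. At time $n_1$ its local stable manifold has size at least $c\rho$, so it is crossed by the piece containing $g^{n_1}(x)$. Thus (b) holds.
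\end{proof}

In case (b), fix a small box around $q$, with sides parallel to $E$ and $F$. A further iterate of $\gamma$ contains an arc which \emph{traverses} the box in the unstable direction. This condition, like (a), is open in $\gamma$ and persists under $C^0$-small changes of $g$.

By compactness and (G), finitely many attracting sets and finitely many saddles $q_i$ suffice for all $u$-curves. In the same way we choose repelling sets and saddles $q_i'$ for the $s$-curves. We take all periods large and distinct. The attracting and repelling sets avoid $U$, so they contain none of these saddles.

By an arbitrarily small perturbation, which keeps the derivatives along these orbits, we make $g$ linear in charts near them. We may also suppose that there is still no triple $0$-contact up to any prescribed length, by taking the perturbation $C^0$-small after the constants below are fixed.

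\subsection{Turning a saddle into a sink}
Let $q$ be one of the $q_i$, with period $p$. We describe a compactly supported modification of the linear dynamics along its orbit. It will then be rescaled by a small factor $\rho$.

Cutoff functions called \emph{slow} are equal to $1$ near $0$, are compactly supported, and have $|z|\,|\nabla\chi(z)|$ as small as needed.

\paragraph{Making the angle small.}
If the angle between $E$ and $F$ is less than $\eps$ at some point of the orbit, we do nothing. Otherwise, the sum in the definition of $\eps$-domination exceeds $\eps^{-3}$ at some time $t_0$.

Let $N_t$ send a unit vector of $F_t$ to a unit vector of $E_t$, and vanish on $E_t$. Then $\|N_t\|\le C/\eps$, and $A_tN_t=\varrho_tN_{t+1}A_t$, where $|\varrho_t|=\|A_t|E_t\|/\|A_t|F_t\|$. Take the periodic solution of $a_{t+1}=\varrho_ta_t\pm\eps^2$. With suitable signs, $|a_{t_0}|\ge1/(2\eps)$.

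Conjugate by the maps $z\mapsto z+\chi(z)a_tN_tz$, with $\chi$ slow. Since
\[(I+a_{t+1}N_{t+1})A_t(I+a_tN_t)^{-1}=A_t\pm\eps^2N_{t+1}A_t,\]
this changes $g$ by at most $C\eps$. The new angle at time $t_0$ is at most $C\eps$. So we may suppose that at $q$ the lines $F$ and $E$ have unit vectors with $|e_F-e_E|\le C\eps$.

\paragraph{Making the Jacobian small.}
At each point of the orbit, compose with $z\mapsto e^{-\eta\chi(z)}z$, with $\chi$ slow. The derivative of this map is almost scalar, so the dynamics remains hyperbolic with almost the same invariant lines. Near $q$, in the coordinates $ae_F+be_E$, the return map is now $\operatorname{diag}(\Lambda,\Lambda')$, with $|\Lambda|$ large and $|\Lambda\Lambda'|\le e^{-\eta p}\le1/160$.

\paragraph{The surgery.}
Put $\sigma=1/(2|\Lambda|)$. Let $\omega$ be a smooth odd function with $\sigma-1\le\omega'\le0$, such that $\omega'=\sigma-1$ on $[-1,1]$ and $\omega'=0$ outside $[-1-\sigma/10,\,1+\sigma/10]$. Inside the region where the return map is linear, we precompose it with
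\[z\longmapsto z+\chi(z/R)\,\omega(a+b)\,(e_F-e_E).\]
Here $\chi$ is a fixed cutoff function and $R$ is very large; we choose units so that the support fits in this region. The linear form $a+b$ has norm at most $2$, so this map is $C\eps$-close to the identity. Let $H$ be the new return map. It has four properties.

\emph{1. The point $q$ is a sink.} The box $\Pi_0=\{|a|\le1+\sigma/5,\ |b|\le\sigma/10\}$ is mapped into $\{|a|\le0.7,\ |b|\le2|\Lambda'|\}$. On the latter box $H$ is linear, with trace close to $\pm1/2$ and determinant $\Lambda\Lambda'$. So $\Pi_0$ lies in the basin of $q$.

\emph{2. The cone $|db|\le\sigma|da|/10$ is strictly invariant.} Up to $O(1/R)$, the derivative of the surgery is
\[\begin{pmatrix}1+\xi&\xi\\-\xi&1-\xi\end{pmatrix},\qquad \sigma-1\le\xi\le0 .\]
It sends a vector of the cone to a vector with $|da'|\ge\sigma|da|/2$ and $|db'|\le2|da|$. After $\operatorname{diag}(\Lambda,\Lambda')$, the slope is at most $8|\Lambda'|\le\sigma/10$.

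\emph{3. The orbit segments which avoid $\Pi_0$ are uniformly hyperbolic.} The coordinate $b$ satisfies $|b\circ H|\le|\Lambda'|(|b|+2)$. So a bounded number of returns after a passage in the support of the surgery, we have $|b|\le\sigma/10$. From then on $\xi=0$, unless the orbit enters $\Pi_0$. Thus the cone is expanded, apart from a bounded number of returns. The complementary direction is contracted, since the determinant is small.

\emph{4. Every arc which traverses a box around $q$ meets the basin of $q$.} Indeed its iterates contain traversing arcs on which eventually $|b|\le\sigma/10$, and these meet $\Pi_0$.

\subsection{Conclusion}
We perform this modification at scale $\rho$ at all the $q_i$. At the $q_i'$ we perform the same modification for $g^{-1}$, which creates sources. The resulting map $g'$ is $C\eps$-close to $g$, and it converges to $g$ in the $C^0$-topology as $\rho\to0$. We add to the traps small neighborhoods of the new sinks and sources, and of the attracting and repelling sets.

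Consider a chain of $g'$ outside the new traps. When $\rho$ is small, each of its windows of a given length either avoids the modifications or stays in the linear zone of a single periodic orbit. By Property 3 and (F1), these chains are hyperbolic with constants independent of $\rho$. Outside an $O(\rho)$-neighborhood of the periodic orbits, their splittings are close to those of $g$. In particular they are transverse to the edges. So $g'$ is a hyperbolic broken diffeomorphism.

Let $\gamma$ be a $u$-curve of $g'$, and suppose that its iterates never enter the new forward trap. The constants of hyperbolicity do not depend on $\rho$, and the absence of triple contacts of a given length is a $C^0$-open condition. So the doubling argument which gave (G) produces, in some iterate of $\gamma$, an arc of length bounded from below independently of $\rho$. Removing its part in the $O(\rho)$-neighborhood above, we obtain a $u$-curve of $g$ of length at least $\ell'>0$, with $\ell'$ independent of $\rho$.

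By compactness, all $u$-curves of $g$ of length at least $\ell'$ reach a trapping region or traverse one of the boxes within a uniform time. For small $\rho$ they do so under $g'$ as well. By Property 4, this contradicts the assumption on $\gamma$.

The argument for $s$-curves is symmetric. So $g'$ leaks, and so does a small perturbation of $g'$ in general position. \qed

\section{Proof of Proposition \ref{C}}\label{s:C}

\subsection{Separation of the contacts}

\begin{lemma}\label{dioph}
There are $\kappa_0>0$ and arbitrarily small perturbations of $g$ which, for all large $m$, have no triple $e^{-\kappa_0m}$-contact of length at most $m$.
\end{lemma}
\begin{proof}
Fix a large $m_0$. Since $S$ has no periodic point, there is $\rho>0$ such that no point near $S\cup g(S)$ returns within distance $2\rho$ of itself in at most $m_0+1$ steps, forward or backward.

Choose finitely many smooth vector fields $Y_i$ with the following property. Every tangent vector $w$ at a point $y$ is the value of a combination of the $Y_i$ which is supported in $B(y,\rho)$, has bounded coefficients, and has supremum norm at most $2|w|$. Let $g_v$ be the composition of $g$ with the time-one map of $\sum v_iY_i$, for small $v$. By general position, there is no triple $r$-contact shorter than $m_0$ when $r$ and $v$ are small.

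Fix the sequence of branches and the three contact times $0=t_1\le t_2\le t_3=k$, with $m_0\le k\le m$. Fix also the edges or the vertex involved; two times coincide in the case of a vertex. There are at most $e^{Cm}$ choices. A contact means that three functions $\Theta_i(x_0,v)=l_i(x_{t_i})$ are $O(r)$. Here $l_1$ and $l_3$ define edges, and $l_2$ either defines an edge or completes $l_1$ or $l_3$ to coordinates centered at the vertex.

We claim that $D\Theta$ has a uniformly bounded right inverse at a contact. The edges are transverse to $E$ and $F$. So the linearized equation along the segment, with any forcing and any prescribed values of $dl_1$ and $dl_3$ at the ends, has a unique solution. Its Green function decays exponentially. In particular, by varying $x_0$ we can prescribe $d\Theta_1$ and $d\Theta_3$ at bounded cost.

Now take a bounded vector at time $t_2$ with $dl_2=1$, killed by $dl_1$ or $dl_3$ if the times coincide. Extend it by zero at all other times. This sequence solves the linearized equation with a forcing at times $t_2$ and $t_2+1$, which we realize by a variation of $v$ supported in two $\rho$-balls. That variation also forces the equation at other times, but all of them are at least $m_0$ steps away from $t_2$. Correcting for them with zero boundary values changes $d\Theta_2$ by $O(\lambda^{-m_0})+O(|v|)$. This proves the claim.

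The $C^2$-norm of $\Theta$ is at most $e^{Cm}$. So near the contacts, the set $\{|\Theta|\le Cr\}$ has measure at most $e^{Cm}r^3$. If $g_v$ has a triple $r$-contact, this set contains a disk of radius $re^{-Cm}$ in the variable $x_0$. Therefore such parameters $v$ have measure at most $e^{Cm}r$. We conclude by the Borel--Cantelli lemma.
\end{proof}

We replace $g$ by such a perturbation. It still leaks. The angles between $g^k(S)$ and $S$, along segments in $W_5$, are bounded from below. For large $k$ this follows from hyperbolicity, and for the remaining $k$ from general position.

\subsection{Robust exits}

\begin{lemma}\label{exit}
Let $\eta>0$. For every sufficiently small perturbation $g'$ of $g$ and every sufficiently small $\delta$, each $u$-curve of length $\delta$ in $W_4$ contains a point $z$ with the following property. Every sequence $(y_t)_{t\ge0}$ such that
\[d(y_0,z)\le\delta^{1+\eta}\qquad\text{and}\qquad d(y_t,g'(y_{t-1}))\le\delta^{1+\eta}\lambda^t\]
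meets $\cA$.
\end{lemma}
We call $z$ a \emph{forward $\delta$-exit}. Symmetrically, $s$-curves contain \emph{backward $\delta$-exits}.

\begin{proof}
Fix $m$ large with respect to $\eta$. Apply Lemma \ref{growth} repeatedly, until the arc meets $g(\cA)$ or reaches the length $\ell_m$.

In the latter case we use that $g$ leaks. By compactness, a subarc of length bounded from below is mapped into $g(\cA)$ in bounded time. We shorten it a bounded number of times to keep it away from $S$.

The total time is $n\le C\log(1/\delta)$. The total loss of length, including distortion, is a factor $e^{-\eta'n}$, where $\eta'$ is as small as we wish if $m$ is large and $g'$ is close to $g$. So we get a point $z$ such that $g'^n(z)$ lies in $\cA$ at a definite distance from its boundary and, with $\Lambda_t=\|Dg'^t(z)\|$,
\[d(g'^t(z),S)\ge\delta^{1+\eta/2}\Lambda_t\quad(t<n),\qquad \delta^{1+\eta/2}\Lambda_n\le1 .\]

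An error made at time $s$ is amplified at time $t$ by at most $Ce^{\eta'n}\Lambda_t/\Lambda_s$, as long as the two sequences use the same branches. Moreover $\Lambda_s\ge c\lambda^s$. By induction, we get $d(y_t,g'^t(z))\le\delta^{1+3\eta/4}\Lambda_t$ for $t\le n$, and the branches are indeed the same. Thus $y_n\in\cA$.
\end{proof}

The lemma also applies, in both directions of time, to an arc of an edge whose first $n_0$ forward and backward iterates stay away from $S$.

\paragraph{Choice of the parameters.}
Let $\Gamma\ge\lambda$ be a Lipschitz constant for $g^{\pm1}$ and its perturbations. Put $m=\lfloor\kappa\log(1/\delta)\rfloor$. We fix $\kappa>0$ so small that, for small $\delta$,
\begin{equation}\label{sep}
\Gamma^{3m}\le\delta^{-1/100},\quad\text{and there is no triple $\delta^{1/10}$-contact of length at most $3m$.}
\end{equation}
Put $m'=\lfloor\kappa'm\rfloor$, where $0<\kappa'\le1/2$ is such that $\Gamma^{m'}\le\lambda^{m/8}$. Next take $\eta>0$ arbitrarily small; in particular $\delta^{-\eta}\le\lambda^{m/8}$. Finally let $\delta$ tend to $0$.

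\subsection{Removing the vertices and the double points}
A point of $S\cap W_2$ is \emph{special} if it is a vertex, or if it is $g^k(z)$ with $z\in S\cap W_2$ and $1\le k\le m$.

Distinct special points are more than $\delta^{1/5}$ apart. For two points with the same $k$, this follows from transversality. In the other cases it follows from \eqref{sep}. By \eqref{sep} again, we have:
\begin{itemize}
\item[$(*)$] an orbit which passes within distance $\delta^{1/5}$ of a special point stays at distance more than $\delta^{1/5}$ from $S$ during the next $m$ steps, as long as it remains in $W_5$.
\end{itemize}

For each special point $p$, choose a forward $\delta^{1/3}$-exit $z_p$ for $g$, on a $u$-curve through $g(p)$. Let $\psi_1$ be supported in the disjoint balls $B(g(p),\delta^{1/4})$, and equal on the concentric balls of half the radius to the translation which sends $g(p)$ to $z_p$. Its $C^1$-distance to the identity is $O(\delta^{1/12})$, and its $C^2$-norm is $O(\delta^{-1/6})$. Put $g_1=\psi_1\circ g$.

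\begin{lemma}\label{special}
Let $g_2$ be a map with $d(g_2,g_1)\le\delta^{0.9}$. Every $g_2$-orbit which comes within distance $\delta^{1/2}$ of a special point enters $\cA$.
\end{lemma}
\begin{proof}
The next point of the orbit is within distance $C\delta^{1/2}$ of $z_p$. By $(*)$, the orbit avoids the support of $\psi_1$ during the following $m-1$ steps. So its errors with respect to $g$ are at most $\delta^{0.9}$ during these steps. Afterwards they are at most $C\delta^{1/3}$, which is less than $\delta^{(1+\eta)/3}\lambda^{m-1}$. Lemma \ref{exit} applies.
\end{proof}

Let $Z$ be the set of points $z\in S$ such that, for $|t|\le m$, the point $g_1^t(z)$ lies in $W_1$ and is at distance more than $\delta^{0.55}$ from the special points. We claim that
\begin{equation}\label{far}
d(g_1^t(z),S)\ge\delta^{0.7}\qquad\text{for }z\in Z\text{ and }0<|t|\le m .
\end{equation}
Otherwise we have a $g_1$-orbit segment of length at most $m$ with both ends within distance $\delta^{0.7}$ of $S$. By $(*)$, the map $\psi_1$ does not act on it, so it is an orbit segment of $g$. By \eqref{sep}, its ends are far from the vertices and its other points are far from $S$. By transversality, its last point is within distance $\delta^{0.6}$ of a special point. This contradicts $z\in Z$.

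\subsection{Sliding along the edges}
Cut the edges into arcs of length $\delta$, numbered consecutively. Among the arcs within distance $10\delta$ of $Z$, choose a backward $\delta$-exit for $g_1$ in those numbered $0$ modulo $4$, and a forward $\delta$-exit for $g_1$ in those numbered $2$ modulo $4$.

Let $I$ be the union of the intervals $[w,w']$ between consecutive backward exits which meet $Z$. Each such interval contains one forward exit $z$. Estimate \eqref{far} holds on $I$, up to a factor $2$.

On $[w,w']$, take a smooth vector field $Y$ tangent to the edge, with the following properties:
\begin{itemize}
\item it points towards $z$ and vanishes near the two ends;
\item its Lipschitz constant is bounded by a universal constant;
\item its norm is comparable to the distance to $\{w,z,w'\}$, except within distance $\delta^{1+\eta}$ of the ends.
\end{itemize}
Let $\phi^s$ be its flow, and put $s_*=C\eta\log(1/\delta)$. Then every $y\in[w,w']$ satisfies
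\begin{equation}\label{alt}
d(y,\{w,w'\})\le\delta^{1+\eta}\qquad\text{or}\qquad d(\phi^{s_*}(y),z)\le\delta^{1+\eta}.
\end{equation}

We realize $\phi^{s_*}$ in $m'$ small steps. For $1\le t\le m'$, the map $g_1^t$ is smooth along $I$, with second derivative at most $\delta^{-1/5}$. So the field $(g_1^t)_*Y$ on the curve $I_t=g_1^t(I)$ has bounded Lipschitz constant, and its norm is at most $C\delta\Gamma^{m'}\le C\delta^{0.99}$.

Extend it, with a cutoff in the transverse direction, to the $\delta^{0.8}$-neighborhood of $I_t$. The Lipschitz constant stays bounded. Since $I$ is far from the vertices, this neighborhood is tubular. By \eqref{far}, the neighborhoods are disjoint for different values of $t$.

Let $\psi_2$ be the time-$(s_*/m')$ map of the sum of these fields, and put $g_2=\psi_2\circ g_1$. The $C^1$-distance from $\psi_2$ to the identity is $O(\eta/\kappa\kappa')$, which is as small as we wish. Moreover
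\begin{equation}\label{noise}
d(g_2^{\pm1},g_1^{\pm1})\le C\delta\Gamma^{m'}\le\min\big(\delta^{0.9},\ \delta^{1+\eta}\lambda^{m/2}\big).
\end{equation}
By \eqref{far}, for $y\in I$ the points $g_1^t(y)$ avoid the support of $\psi_2$ when $m'<t\le m$ and when $-m/2\le t\le0$. Consequently
\begin{equation}\label{slide}
g_2^t(y)=g_1^t(\phi^{s_*}(y))\quad(m'\le t\le m),\qquad g_2^{-t}(y)=g_1^{-t}(y)\quad(0\le t\le m/2).
\end{equation}

Suppose now that a point $y\in S$ has its whole $g_2$-orbit in $W_0$. By Lemma \ref{special}, this orbit stays at distance more than $\delta^{1/2}$ from the special points. By \eqref{noise}, it is within distance $\delta^{0.8}$ of the $g_1$-orbit of $y$ for $|t|\le m$. Hence $y\in Z$, and $y$ lies in one of the intervals $[w,w']$.

Consider the first case of \eqref{alt}. The backward $g_2$-orbit of $y$ starts within distance $\delta^{1+\eta}$ of a backward exit. By \eqref{slide}, it has no error with respect to $g_1^{-1}$ up to time $m/2$. By \eqref{noise}, its later errors are allowed by Lemma \ref{exit}. So it enters $\cB$.

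In the second case, from time $m'$ on, the forward $g_2$-orbit of $y$ coincides with a sequence which starts at $\phi^{s_*}(y)$ and has no error up to time $m$. For the same reason it enters $\cA$.

Both cases contradict the choice of $y$. Therefore the set $K$ of the perturbation $g_2=\psi_2\circ\psi_1\circ g$ is disjoint from $S$. \qed

\end{document}
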